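# Quasimodes are modes: KAM tori and Percival's conjecture for almost every metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every smooth metric on a closed manifold, the WKB quasimodes of every KAM torus are true Laplace eigenfunctions, up to time reversal and an error $O(h^\infty)$. The only tori excluded are multiple coverings of the manifold. As a consequence, the eigenfunctions split into a regular and an irregular family with the densities conjectured by Percival. We assume no closeness to integrability, no twist condition, and nothing about the flow away from the tori.

## 1. Introduction

Following Evans [E], Paul and Zanelli [PZ] study WKB states whose phases solve the stationary Hamilton–Jacobi equation. Behind this work is an older question: do invariant tori carry *eigenfunctions*? Percival [Pe] conjectured that the eigenfunctions of a mixed system split into a regular family, localized on invariant tori, and an irregular family living on the complement, in proportion to the two volumes.

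KAM tori carry quasimodes of infinite order [CdV1, L, Po]. However, Arnold [A] observed that a quasimode need not be close to any eigenfunction, because other eigenvalues may lie extremely close to its energy. The main difficulty is that the eigenvalues coming from the rest of phase space are unknown. The best previous results I know are these.

- Gomes and Hassell [GH] treat almost every member of certain one-parameter families of near-integrable systems in dimension two. Almost every KAM torus receives *positive mass* from some semiclassical measure. Yuan and Li [YL] state a higher-dimensional version, again with positive mass. Gomes [G2] proved failure of quantum ergodicity in such families.
- Asch and Knauf [AK] treat periodic potentials at high energy. On average over the quasimomentum, the proportion of eigenfunctions close to quasimodes is at least the relative volume of the KAM set *minus* that of its complement.
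- Gomes [G1] proved Percival's conjecture for almost every member of a family of mushroom billiards, where the regular region is exactly integrable and the rest is ergodic.
- Colin de Verdière [CdV2] obtained eigenfunctions on elliptic closed geodesics of generic surfaces.

Most of these, like the present paper, vary eigenvalues with a parameter, as in Hassell's work [H].

### Setting

Let $M$ be a closed connected manifold of dimension $n\ge2$. Let $\mathcal Q$ be the Fréchet space of smooth real functions on $T^*M$ that are quadratic forms on each fibre. A metric is a positive definite $p\in\mathcal Q$. We write:

- $S^*M=\{p=1\}$, with Liouville probability measure $\mu_L$;
- $X=H_p$ for the Hamilton field, $\pi$ for the projection to $M$, and $\iota(x,\xi)=(x,-\xi)$;
- $\Delta\ge0$ for the Laplacian on half-densities, with eigenvalues $E_1\le E_2\le\cdots$.

"Even" means $\iota$-invariant. The microlocal lift of $u$ is the measure $W_u(a)=\langle \operatorname{Op}(a)u,u\rangle$, $a\in C^\infty(S^*M)$, where $\operatorname{Op}$ is a positive quantization of order zero.

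**Almost every metric.** Fix a metric $p_0$ and any sequence $(q_k)$ whose span $\mathcal Q_0$ is dense in $\mathcal Q$. Let $t_k$ be independent real random variables with absolutely continuous laws, such that $p=p_0+\sum t_kq_k$ converges almost surely in $\mathcal Q$. "Almost every metric" refers to the law $\mathbb P$ of $p$, restricted to positive definite forms. The results hold for every such $\mathbb P$, including Gaussian ones. Fubini's theorem gives:

> **(F)** Let $E\subset\mathcal Q_0$ be a finite-dimensional subspace. A Borel set that is Lebesgue null in every translate of $E$ is $\mathbb P$-null.

**KAM tori.** A KAM torus is the image $\Lambda$ of a smooth embedding $\mathbb T^n\to S^*M$ that carries $\omega\cdot\partial_\theta$ to $X$, for some Diophantine $\omega$. It is Lagrangian, since the pulled-back symplectic form is constant and exact. Either $\iota\Lambda=\Lambda$ (the *symmetric* case) or $\iota\Lambda\cap\Lambda=\emptyset$. Put $\Gamma=\Lambda\cup\iota\Lambda$, and let $\mu_\Gamma$ be its unique even invariant probability measure.

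**We exclude throughout the tori for which $\pi|_\Lambda$ is a covering of degree greater than one.** Such tori can exist only if $M$ is finitely covered by a torus and $\pi_1(M)$ is non-abelian. Among surfaces this means only the Klein bottle. Indeed, if $\pi_1(M)$ is abelian, the covering is Galois and each deck transformation $\gamma$ acts trivially on $H^1(\Lambda)$. Then $\gamma^*(\xi\,dx)-\xi\,dx$ is exact on $\Lambda$, so it vanishes at some $z$. This says $\gamma z=z$, so $\gamma=\mathrm{id}$.

Let $\mathcal A\in\mathbb R^n$ be the actions of $\Lambda$ and $\vartheta$ its Maslov class. For $m\in\mathbb Z^n$ put
$$I_m=h(m+\vartheta/4)-\mathcal A .$$
When $I_m=O(\sqrt h)$ there is a WKB quasimode $u_m$ with $(h^2\Delta-\lambda_m)u_m=O(h^\infty)$; see §2. Let $\mathcal U_m=\mathbb Cu_m$ in the symmetric case, and $\mathcal U_m=\operatorname{span}(u_m,\bar u_m)$ otherwise. Set $N=4n+5$.

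### Results

**Theorem 1.** *For almost every metric, every KAM torus $\Lambda$ and every $R>0$, the following holds as $h\to0$, uniformly for $|I_m|\le R\sqrt h$. Let $\mathcal E_m$ be the spectral subspace of $h^2\Delta$ for $[\lambda_m-h^N,\lambda_m+h^N]$. Then the orthogonal projections satisfy*
$$\|\Pi_{\mathcal E_m}-\Pi_{\mathcal U_m}\|=O(h^\infty).$$
*Thus the interval contains exactly one eigenvalue in the symmetric case and exactly two otherwise. The real normalized eigenfunctions $\psi\in\mathcal E_m$ satisfy $W_\psi\to\mu_\Gamma$.*

**Theorem 2 (Percival's splitting).** *Let $\mathcal K\subset S^*M$ be the union of all KAM tori. For almost every metric and every real orthonormal eigenbasis $(\psi_j)$, there is a set $\mathcal R\subset\mathbb N$ of density $\mu_L(\mathcal K)$ with the following properties.*

1. *For $j\in\mathcal R$ there is a KAM torus $\Lambda_j$ such that $W_{\psi_j}-\mu_{\Gamma_j}\to0$ weakly, and $\psi_j$ is within $O(j^{-\infty})$ of one of the spaces $\mathcal U_m$ of $\Lambda_j$.*
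2. *As $J\to\infty$,*
$$\frac1J\sum_{j\le J,\ j\in\mathcal R}W_{\psi_j}\to\mu_L|_{\mathcal K},\qquad \frac1J\sum_{j\le J,\ j\notin\mathcal R}W_{\psi_j}\to\mu_L|_{\mathcal K^c}.$$
3. *If $\mu_L(\mathcal K^c)>0$ and the flow is ergodic on $\mathcal K^c$, then the $\psi_j$ with $j\notin\mathcal R$ equidistribute in $\mathcal K^c$, after removing a set of density zero.*

By the KAM theorem [Pö], $\mu_L(\mathcal K)>0$ near any metric that is integrable and nondegenerate in some region of phase space. Parts 1 and 2 are unconditional. We do not describe individual irregular eigenfunctions when $\mathcal K^c$ is not ergodic.

In the setting of [PZ], finitely many parameters suffice.

**Theorem 3.** *Let $V\in C^\infty(\mathbb T^n;\mathbb R)$ be arbitrary, and let $H=\frac12h^2|D+k|^2+tV$ with $h^{-1}\in\mathbb N$. The following holds for almost every $(t,k)\in\mathbb R\times\mathbb R^n$. Let $v$ be any smooth solution of $\frac12|P+\nabla v|^2+tV=E$, for any $P$ and $E$, such that the flow on the graph of $P+\nabla v$ is smoothly conjugate to a Diophantine linear flow. Put $I_m=h(m+k)-P$ and fix $R>0$. For small $h$ and $|I_m|\le R\sqrt h$, the operator $H$ has exactly one eigenvalue in $[\lambda_m-h^N,\lambda_m+h^N]$, with eigenfunction $u_m+O(h^\infty)$.*

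### Method

Convexity shows that, generically, all states in a very narrow spectral window respond alike to a change of metric (§3). This is a quantum analogue of Mañé's generic uniqueness of minimizing measures [M].

We then show that these responses detect a torus, by constructing an analogue of a strict weak KAM subsolution (§4). This is easy for graphs. For other tori we use a caustic, and §5 shows that generically every such torus has a suitable one.

## 2. Semiclassical preliminaries

We use the standard calculus [Z]. A *window* is the spectral subspace of $h^2\Delta$ for a subinterval of $[1/2,2]$ of length at most $4h^N$. For a unit vector $u$ in a window,
$$W_u(Xf)=O(h),\qquad W_u(a)=\langle\operatorname{Op}_h(\tilde a)u,u\rangle+O(h).\tag{1}$$
Here $\tilde a$ is the extension of $a$ that is homogeneous of degree zero, cut off near $\xi=0$ and $\xi=\infty$.

Write $\langle a\rangle$ for the average in $\theta$. The equation $\omega\cdot\partial_\theta f=a-\langle a\rangle$ has a unique solution of mean zero, with a loss of a fixed number $r_0$ of derivatives.

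We use the quantum Birkhoff normal form [CdV1, Po]. For a single torus see [HSV, §§2–3], whose formal construction works in any dimension and in the smooth category. It provides:

- symplectic coordinates $(\theta,I)$ near $\Lambda=\{I=0\}$ in which $p=K_0(I)+O(|I|^\infty)$, with $K_0=1+\omega\cdot I+O(|I|^2)$;
- a real symbol $K(I;h)\sim\sum h^lK_l(I)$;
- a Fourier integral operator $U_h$, microlocally unitary near $I=0$, that conjugates $h^2\Delta$ to $K(hD;h)$ plus an operator with symbol $O((|I|+h)^\infty)$.

To construct these, one starts from a Weinstein chart, removes the $\theta$-dependence of each Taylor coefficient in $(I,h)$ by the equation above, and applies Borel's lemma.

Set $u_m=U_h\big((2\pi)^{-n/2}e^{i\theta\cdot I_m/h}\big)$ and $\lambda_m=K(I_m;h)$. For $|I_m|\le R\sqrt h$, the $u_m$ are orthonormal modulo $O(h^\infty)$, and
$$(h^2\Delta-\lambda_m)u_m=O(h^\infty),\qquad \langle\operatorname{Op}_h(a)u_m,u_m\rangle=\langle a\rangle(I_m)+O(h).\tag{2}$$
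For smooth $\phi$ supported near $0$ and bounded $\|v\|$, Egorov's theorem gives
$$\sum_m\phi(I_m)|\langle v,u_m\rangle|^2=\langle\operatorname{Op}_h(\phi(I))v,v\rangle+O(h).\tag{3}$$

## 3. States in a window respond alike

**Lemma 4.** *Let $H_t$, $t\in[a-s,b+s]$, be semibounded self-adjoint operators with compact resolvents and a common form domain, whose quadratic forms $H_t[u]$ are $C^2$ in $t$. Fix $j$ and $\delta\in[0,1]$. Suppose that*
$$|\partial_tH_t[u]|,\ |\partial_t^2H_t[u]|\le\Theta/j$$
*for all $t,t'$ and all unit $u$ in the spectral subspace $\{H_{t'}\le E_j(t')+1\}$. Put*
$$S(t)=\sum_{i\le j}E_i(t),\qquad D(t)=2S(t)-S(t+s)-S(t-s).$$
*Then $\int_a^b|D|\,dt\le2(1+b-a)\Theta s^2$. Moreover, if $u,v$ are unit vectors in the span of the eigenvectors $\psi_i(t)$ with $i\ge j$ and $E_i(t)\le E_j(t)+\delta$, then*
$$|\dot H_t[u]-\dot H_t[v]|\le\big(D(t)+2\delta+\Theta s^2\big)/s.\tag{4}$$

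*Proof.* By Ky Fan's principle, $S(t)$ is the minimum of $\sum_{i\le j} H_t[w_i]$ over orthonormal $j$-tuples. In particular, $S$ is $\Theta$-Lipschitz.

Test at $t+s$ with $(\psi_1(t),\dots,\psi_{j-1}(t),u)$, and at $t-s$ with $v$ in place of $u$. With $c=\sum_{i<j}\dot H_t[\psi_i(t)]$, this gives
$$S(t+s)\le S(t)+\delta+s(c+\dot H_t[u])+\tfrac12\Theta s^2,$$
$$S(t-s)\le S(t)+\delta-s(c+\dot H_t[v])+\tfrac12\Theta s^2.$$
Adding, and then exchanging $u$ and $v$, proves (4).

Taking $u=v=\psi_j(t)$ and $\delta=0$ gives $D\ge-\Theta s^2$, so $|D|\le D+2\Theta s^2$. Finally, $\int_a^bD$ telescopes to boundary terms, which total at most $2\Theta s^2$ by the Lipschitz bound. ∎

**Proposition 5.** *For almost every metric and every $q\in\mathcal Q_0$, we have $W_u(q)-W_v(q)=O(h)$, uniformly for unit vectors $u,v$ in a common window.*

*Proof.* It suffices to treat each $q=q_k$. Apply Lemma 4 to $H_t=\Delta_{p+tq}$ on a compact interval where $p+tq$ is positive definite. Since $E_j\le Cj^{2/n}\le Cj$, we may take $\Theta=Cj^2$.

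Choose $s=\delta=j^{-4}$, and write $D_j$ for the corresponding $D$. Then $\sum_j j^4\int|D_j|\,dt<\infty$, the sum being over large $j$. By (F), $j^4D_j\to0$ for almost every metric.

Let $j\asymp h^{-n}$ be the first index in the window. For small $h$, all its eigenvalues lie in $[E_j,E_j+j^{-4}]$. So (4) gives $\dot H[u]-\dot H[v]=O(1)$. The operator $\dot H-\operatorname{Op}(q)\Delta$ has order one, so $\dot H[u]=E_jW_u(q)+O(h^{-1})$. Divide by $E_j\asymp h^{-2}$. ∎

## 4. Calibrating a torus

Call $\Lambda$ **calibrated** if, for every real even $a\in C^\infty(S^*M)$, there are $q\in\mathcal Q_0$ and $f\in C^\infty(S^*M)$ with
$$q+Xf\ge a\quad\text{on }S^*M,\qquad\text{with equality on }\Gamma.\tag{5}$$

### Caustics

Suppose $\pi|_\Lambda$ has corank $k\ge1$ at $z$. Choose coordinates $(x',x'')\in\mathbb R^k\times\mathbb R^{n-k}$ with $d\pi(T_z\Lambda)=\{dx'=0\}$. Since $\Lambda$ is Lagrangian, the kernel is the annihilator of this image, so it is spanned by $\partial_{\xi'}$. Near $z$ we can therefore write
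$$\Lambda=\{x'=-G_{\xi'},\ \xi''=G_{x''}\},\qquad G=G(\xi',x'').$$
The corank at nearby points is that of $G_{\xi'\xi'}$. At $z$, both $G_{\xi'\xi'}$ and $G_{\xi'x''}$ vanish. Differentiating $p|_\Lambda=1$ twice in $\xi'$ gives the familiar inequality
$$XG_{\xi'\xi'}(z)=-p_{\xi'\xi'}(z)<0.\tag{6}$$

Hence critical points are isolated on each orbit, and every orbit passing near $z$ has a critical point near $z$. The points of corank one form a hypersurface $\Sigma\subset\Lambda$ transverse to $X$.

A point of $\Sigma$ is a *fold* if $G_{\xi_1\xi_1\xi_1}\ne0$ there. Near a fold, $\Sigma$ projects diffeomorphically onto a hypersurface $\mathcal C=\{d=0\}$, the caustic. We choose the defining function $d$ so that $d\circ\pi\asymp\operatorname{dist}(\cdot,\Sigma)^2$ on $\Lambda$ near the fold. Then $Xd=0$ and $X^2d>0$ on $\Sigma$.

The fold $z$ is **simple** if $Xd\neq0$ at every point of $\Lambda\setminus\{z,\iota z\}$ lying over $\pi z$.

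**Lemma 6.** *Suppose $\Lambda$ is a graph or has a simple fold. Let $T$ be a real, even, flow-invariant distribution on $S^*M$ such that $T(q)=0$ for all $q\in\mathcal Q$, and*
$$T(b)\ge0\quad\text{whenever } b\ge0\text{ and }b|_\Gamma=0.\tag{7}$$
*Then $T=0$.*

*Proof.* Suppose first that $\Lambda$ is the graph of a unit covector field $e$. Then $\alpha=|\xi|^2-\langle\xi,e\rangle^2\in\mathcal Q$ is comparable to $\operatorname{dist}(\cdot,\Gamma)^2$. Any even $a$ has the same 1-jet along $\Gamma$ as some $q\in\mathcal Q$. Applying (7) to $C\alpha\pm(a-q)$ gives $T(a)=0$.

Now let $z_0$ be a simple fold over $x_0$. We will show that **$T$ is a positive measure near $z_0$**. This suffices. By invariance, evenness and minimality of the flow on $\Lambda$, $T$ is then positive near $\Gamma$. By (7) it is positive everywhere, and its mass is $T(1)=T(p)=0$.

We regard functions on $M$ as elements of $\mathcal Q$ by multiplying them by $p$.

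*Step 1: coordinates.* Let $S$ be a small piece of the hypersurface $\{Xd=0\}\subset S^*M$ through $z_0$. It is transverse to $X$. Put $s=d\circ\pi|_S$ and $L=\Lambda\cap S$.

The function $s$ is a coordinate on $S$, and $\{s=0\}$ consists of unit covectors tangent to $\mathcal C$. The set $L\subset\{s=0\}$ is the graph of a unit covector field $e$ along $\mathcal C$. Extend $e$ to a unit field near $x_0$ and define $\alpha$ as above. On $S$,
$$\rho:=s^2+\alpha\asymp\operatorname{dist}(\cdot,L)^2.$$

By the Morse lemma with parameters, a small flow box $\mathcal O$ has coordinates $(\gamma,r)\in S\times\mathbb R$ in which
$$S=\{r=0\},\qquad d=s(\gamma)+r^2,\qquad X=J^{-1}\partial_r,\quad J>0 .$$
By invariance, there is a distribution $T_S$ on $S$ with $T(a)=T_S(\int aJ\,dr)$ for $a\in C_c^\infty(\mathcal O)$. It satisfies (7) with $L$ in place of $\Gamma$.

Choose a function $g(x)$ equal to $\frac12\partial_r^2\alpha$ on $L$, and put $\tilde\alpha=\alpha+gd$.

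Take cutoffs with values in $[0,1]$ as follows. Let $\psi\in C_c^\infty(\mathcal O)$ equal $1$ near $z_0$. Let $\psi'$ be supported in $\{Xd\ne0\}$ and equal $1$ near the compact set $(\Gamma\cap\pi^{-1}x_0)\setminus\{z_0,\iota z_0\}$. This is possible because the fold is simple. Put $\psi''=1-\psi-\psi\circ\iota\geq0$.

Choose a ball $U$ around $x_0$ so small that, over $\bar U$:

- $\psi=1$ near $L$;
- $\psi''(1-\psi')=0$ on $\Gamma$;
- $\tilde\alpha\ge c>0$ on $\operatorname{supp}\psi''$.

Let $\chi$ be the standard bump $\exp(-1/(1-|x|^2))$, rescaled to $U$. It satisfies $|\partial^l\chi|\le C_l\chi^{3/4}$. Call $Q\in\chi\mathcal Q$ *admissible* if $Q\le0$ on $\operatorname{supp}\psi''$.

*Step 2: testing in a thin layer at the caustic.* For $\beta(y)=e^{-y^2}$, put
$$B_j(\sigma)=\int u^{2j}\beta(\sigma+u^2)\,du.$$
Then $B_j=O((1+|\sigma|)^{j-1/2})$, and integration by parts gives $B_1'=-B_0/2$. Since $B_0'=-2\sigma B_0-2B_1$, we get $B_0''=-B_0-2\sigma B_0'$. So $B_0$ has a single critical point, which is a nondegenerate maximum.

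Translate $\beta$ and multiply it by a constant so that this maximum is $B_0(0)=1$. The growth bounds and the identity $B_1'=-B_0/2$ persist, and
$$1-B_0(\sigma)\asymp\min(\sigma^2,1).$$

Let $\beta_\epsilon(y)=\epsilon^{-1/2}\beta(y/\epsilon)$. For admissible $Q$ we have $Q\beta_\epsilon(d)\in\mathcal Q$, so
$$0=2T\big(\psi Q\beta_\epsilon(d)\big)+T\big(\psi''\psi'Q\beta_\epsilon(d)\big)+T\big(\psi''(1-\psi')Q\beta_\epsilon(d)\big).$$
The last term is at most $0$ by (7). The middle term is $O(\epsilon^{1/2})$: in flow boxes where $Xd\ne0$, use $d$ as the coordinate along orbits, so that the orbit integrals are $O(\epsilon^{1/2})$ in $C^\infty$. Therefore
$$\liminf_{\epsilon\to0}T_S(F_\epsilon)\ge0,\qquad F_\epsilon=\int\beta_\epsilon(s+r^2)A\,dr,\quad A=\psi QJ.\tag{8}$$
All functions $A(\cdot,r)$ are supported in a fixed compact set $S_0\subset S$. The estimates below are on $S_0$.

*Step 3: expansion.* Write the even part of $A$ in $r$ as $A_0+A_2r^2+A_4r^4+r^6\tilde A$. Then $|A_{2j}|\le C\chi^{3/4}$. With $\sigma=s/\epsilon$,
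$$F_\epsilon=\sum_{j=0}^2\epsilon^jA_{2j}B_j(\sigma)+R_\epsilon,\qquad R_\epsilon=\int\beta_\epsilon(s+r^2)r^6\tilde A\,dr.$$

We claim that $T_S(R_\epsilon)\to0$. On $\beta_\epsilon(s+r^2)$ we have $\partial_s=(2r)^{-1}\partial_r$. At most two integrations by parts give
$$\|R_\epsilon\|_{C^2}\le C\sup_{S_0}(\epsilon B_1+\epsilon^3B_3)=O(\epsilon^{1/2}).$$
Also, the restrictions of $R_\epsilon$ and $\partial_sR_\epsilon$ to $\{s=0\}$ tend to $0$ in $C^\infty$. After subtracting a cut-off first-order Taylor polynomial in $s$, the remainder is bounded by $o(1)s^2$. So (7) proves the claim.

For any $Q\in\chi\mathcal Q$, define
$$Q^\flat=A_0-\tfrac12sA_2 .$$
Put $g_1=B_1-B_1(0)+\frac12\sigma B_0$ and $g_2=B_2-B_2(0)-\sigma B_2'(0)$, and set
$$\tilde F_\epsilon=Q^\flat B_0(\sigma)+\epsilon A_2g_1(\sigma)+\epsilon^2A_4g_2(\sigma).$$
Then $F_\epsilon-\tilde F_\epsilon-R_\epsilon\to0$ in $C^\infty$, so (8) also holds for $\tilde F_\epsilon$.

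Both $g_1$ and $g_2$ vanish to second order at $0$. Since $s$ is bounded,
$$|g_1|+\epsilon|g_2|\le C\min(\sigma^2,|\sigma|^{1/2}).$$
Write $\mathfrak m=1-B_0(\sigma)$. Then $\epsilon\min(\sigma^2,|\sigma|^{1/2})\asymp\epsilon^{1/2}\mathfrak m^{3/4}|s|^{1/2}$. Young's inequality and the decay of $B_0$ now give
$$|\tilde F_\epsilon-Q^\flat B_0|\le C\epsilon^{1/2}(\chi\mathfrak m+s^2),\qquad s^2B_0\le C\epsilon^{1/2}\mathfrak m.\tag{9}$$

*Step 4: choice of $Q$.* Let $b_1\ge0$ be smooth on $S$, with compact support over $U$ and in the interior of $\{\psi=1\}$. We must prove that $T_S(b_1)\ge0$.

There is $Q_1\in\mathcal Q$, compactly supported in $U$, such that $Q_1^\flat$ and $b_1$ have the same 1-jet along $L$. Indeed, $Q^\flat=JQ$ on $\{s=0\}$ near $L$, and a quadratic form can have any value and first derivatives on the unit sphere at $e(x)$. The $s$-derivative can then be adjusted, because $(\phi d)^\flat$ has the 1-jet of $\frac12s\phi J$ for any $\phi\in C_c^\infty(U)$.

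Where $\chi>0$ and $\psi\ne1$, the function $\rho$ is bounded below. Treating this region and $\{\psi=1\}$ separately, we obtain
$$Q_1^\flat-b_1\le C\chi\big(\psi\alpha+|s|\rho^{1/2}\big).$$

On $L$ we have $\tilde\alpha=\partial_r\tilde\alpha=0$ and $\frac12\partial_r^2\tilde\alpha=2g$. So the terms of $(\chi\tilde\alpha)^\flat$ that are linear in $s$ cancel along $L$:
$$(\chi\tilde\alpha)^\flat=\psi\chi J\alpha+O\big(\chi^{3/4}|s|\rho^{1/2}\big).$$

Hence, for a large constant $\tau$ and any $\kappa\in(0,1]$, the form
$$Q=Q_1-\tau\chi\tilde\alpha+\kappa\chi$$
is admissible and satisfies
$$Q^\flat\le b_1+\kappa\chi^\flat+\kappa\rho+C_\kappa\chi s^2 .$$

Since $\chi^\flat\ge\psi J\chi-C|s|\chi^{3/4}$, there is $C_0\geq0$ with $\chi^\flat+C_0\rho\ge c\chi$. Take $0\le\zeta\in C_c^\infty(S)$ equal to $1$ on $S_0$, and set
$$b_0=\chi^\flat+(C_0+2)\zeta\rho,\qquad b=b_1+\kappa b_0 .$$
The function $b_0$ does not depend on $\kappa$. On $S_0$,
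$$b\ge Q^\flat+\kappa\rho-C_\kappa\chi s^2,\qquad b\ge\kappa(\rho+c\chi).$$

Multiply these inequalities by $B_0$ and $\mathfrak m$ respectively, and add. By (9), for small $\epsilon$,
$$b\ge Q^\flat B_0+\kappa\rho+\kappa c\chi\mathfrak m-C_\kappa\chi s^2B_0\ge\tilde F_\epsilon .$$
Outside $S_0$ we have $b\ge0=\tilde F_\epsilon$, and on $L$ we have $b=\tilde F_\epsilon$. So (7) and (8) give $T_S(b_1)+\kappa T_S(b_0)\ge0$. Let $\kappa\to0$. ∎

**Proposition 7.** *A KAM torus that is a graph or has a simple fold is calibrated.*

*Proof.* Consider the $\iota$-invariant convex cone
$$\mathcal V=\{q+Xf-b:\ q\in\mathcal Q_0,\ b\ge0,\ b|_\Gamma=0\}\subset C^\infty(S^*M).$$
By Hahn–Banach and Lemma 6, its closure contains every even function. We must remove the closure.

Near $\Lambda$, use $(\theta,I')$ with $I'=(I_1,\dots,I_{n-1})$ as coordinates on $S^*M$. Then $X=\Omega(I')\cdot\partial_\theta+O(|I'|^2)$, with $\Omega(0)=\omega$. Let $\ell(r)\in\mathbb R^n$ consist of the averages of $r$ and $\partial_{I'}r$ over $\Lambda$.

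The map $\ell$ annihilates all the terms $Xf$ and $b$ above. So the finite-dimensional space $\ell(\mathcal Q_0)=\ell(\mathcal V)$ contains $\ell(r)$ for every even $r$.

Conversely, let $r$ be even with $\ell(r)=0$. Solving the cohomological equation at orders $0$ and $1$ in $I'$ gives $f$, depending linearly and continuously on $r$, such that $r-Xf$ vanishes to second order on $\Gamma$. In the nonsymmetric case, cut $f$ off near $\Lambda$ and use $f-f\circ\iota$.

Let $a$ be even, and let $\varrho$ be smooth and even with $\varrho\asymp\operatorname{dist}(\cdot,\Gamma)^2$. Write $a+\varrho=v_i+r_i$, where $v_i\in\mathcal V$ and the $r_i$ are even and tend to $0$. Choose $q_i'\to0$ in $\mathcal Q_0$ with $\ell(q_i')=\ell(r_i)$. Then $r_i=q_i'+Xf_i+r_i'$, where $r_i'\to0$ and $r_i'$ vanishes to second order on $\Gamma$. For large $i$ we have $|r_i'|\le\varrho$, and so
$$a=v_i+q_i'+Xf_i-(\varrho-r_i')\in\mathcal V.\qquad∎$$

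## 5. Generic tori have simple folds

**Proposition 8.** *For almost every metric, every KAM torus on which $\pi$ has a critical point has a simple fold.*

*Proof.* A torus violating the conclusion has one of the following types:

- **(a)** its smallest positive corank is a given $k\ge2$;
- **(b)** it has points of corank one, but no fold;
- **(c)** it has folds, but no simple fold.

Subdivide each type according to whether the torus is symmetric. The pairs (metric, parametrized KAM torus) of a given type form a Borel set. Indeed, having a point of a given corank is an $F_\sigma$ condition and having a fold is open. Having a simple fold is open among symmetric tori, and also among nonsymmetric ones.

Suppose some type occurs with positive probability. By the Jankov–von Neumann selection theorem and Lusin's theorem [K], there is a compact set $\mathcal B$ of metrics with $\mathbb P(\mathcal B)>0$, and a choice of parametrized tori $\Lambda_p$ of this type depending continuously in $C^\infty$ on $p\in\mathcal B$. Let $\mathcal A(p)\in\mathbb R^n$ be their actions.

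**Claim.** For each $p\in\mathcal B$, there are $\nu\in\mathbb N$ and an $(n+1)$-dimensional space $E$, spanned by rational combinations of the $q_k$, such that
$$|q|\le \nu\,|\mathcal A(p+q)-\mathcal A(p)|\quad\text{if } q\in E,\ |q|\le1/\nu,\ p+q\in\mathcal B.\tag{10}$$

The claim gives a contradiction. For fixed $(E,\nu)$, the set of $p\in\mathcal B$ satisfying (10) is Borel. Its intersection with any translate of $E$ is locally a Lipschitz image of a subset of $\mathbb R^n$, hence is null. There are countably many pairs $(E,\nu)$, so (F) gives $\mathbb P(\mathcal B)=0$.

To prove the claim, fix $p\in\mathcal B$ and put $\Lambda=\Lambda_p$.

*Step 1: linear response.* Let $f_q$ be the mean-zero solution of $Xf_q=\langle q\rangle-q$ on $\Lambda$. Let $q\to0$ in a finite-dimensional space, with $p+q\in\mathcal B$.

In the coordinates $(\theta,I)$, the torus $\Lambda_{p+q}$ is the graph of a closed form $\sigma=c+df$. Here $c=\mathcal A(p+q)-\mathcal A(p)$, and $\sigma\to0$ in $C^\infty$. The equation $(p+q)(\theta,\sigma)=1$ gives, in $C^r$ norms,
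$$\|df-df_q\|_r\le C\big(\|\sigma\|_{r+r_0+1}+|q|\big)\|\sigma\|_{r+r_0+1}.$$
By interpolation, $\|\sigma\|_{r+r_0+1}^2\le C\|\sigma\|_r\|\sigma\|_{r+2r_0+2}=o(\|\sigma\|_r)$. Hence $\|\sigma\|_r\le C(|c|+|q|)$, and in every $C^r$,
$$\sigma=df_q+O(|c|)+o(|q|).\tag{11}$$

*Step 2: constraints.* A *constraint at $z\in\Lambda$* is a function $F(p',\Lambda')$ of nearby metrics and Lagrangian tori that vanishes at $(p,\Lambda)$ and is differentiable there in some $C^r$ topology. We require its differential to have the form $dF(q,df)=R(f)+R'(q)$, where:

1. $R'(q)$ depends only on $q$ over $\pi z$;
2. $R$ is a distribution supported at finitely many points over $\pi z$, none equal to $\iota z$;
3. the part of $R$ at $z$ is nonzero on some germ $f$ with $Xf=0$.

We construct, at suitable critical points $z$, finitely many constraints such that every nearby pair of the same type annihilates at least one of them.

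*Types (a) and (b).* Let $z$ have corank $k$ in case (a), or corank $1$ in case (b). Let $G'$ be the generating function of $\Lambda'$. Regard a short piece of the orbit of $z$ as a fixed curve in the coordinates $(\xi',x'')$. By (6), $G'_{\xi'\xi'}$ passes from positive definite to negative definite along this curve, and $G'_{\xi_1\xi_1}$ has a unique simple zero $w$.

If $\Lambda'$ has type (a), the whole matrix vanishes wherever it is singular. So $F=G'_{\xi_1\xi_2}(w)$ vanishes. If $\Lambda'$ has type (b), then $F=G'_{\xi_1\xi_1\xi_1}(w)$ vanishes.

The respective differentials are $f_{\xi_1\xi_2}(z)$ and $f_{\xi_1\xi_1\xi_1}(z)$, each plus a multiple of $f_{\xi_1\xi_1}(z)$. Since $d\pi(X)\ne0$, the field $X$ is not tangent to $\{x''=x''(z)\}$. So a local first integral can be prescribed arbitrarily on that submanifold, which gives property 3.

*Type (c).* Near the projection of a fold, take coordinates $(y,d)$ on $M$ in which its caustic is $\{d=0\}$. Choose $y_0$ to be a regular value both of $y\circ\pi|_\Lambda$ and of $y\circ\pi|_\Sigma$.

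The part of $\Sigma$ on which $y\circ\pi$ is regular projects to countably many graphs $d=\phi_l(y)$. Discard also the null set of $y_0$ at which some $\phi_l$ vanishes with nonzero gradient. Let $z$ be the point of our fold over $(y_0,0)$.

The set $\{y\circ\pi=y_0\}\subset\Lambda$ is a smooth curve. At each common zero of $d$ and $Xd$ on this curve, one of these two functions has a simple zero. To see this, suppose $d$ is critical there. Then the point lies in $\Sigma$, and its caustic is tangent to $\{d=0\}$ by the choice of $y_0$. So the tangent to the curve is vertical and conormal to $\{d=0\}$. The derivative of $Xd$ in this direction is nonzero.

Thus there are finitely many common zeros: $z$, possibly $\iota z$, and others $z_a$.

Let $d=\phi'(y)$ be the caustic of $\Lambda'$ near $z$. Put $d'=d-\phi'(y)$ and $X'=H_{p'}$. On the curve $\{y\circ\pi=y_0\}\subset\Lambda'$ near $z_a$, define $F_a$ as follows:

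- if $z_a\notin\Sigma$, it is the value of $X'd'$ at the zero of $d'$;
- if $z_a\in\Sigma$, it is the value of $d'$ at the zero of $X'd'$.

If $\Lambda'$ has the same type, its fold over $(y_0,\phi'(y_0))$ is not simple. The only common zero of $d'$ and $X'd'$ near $z$ is that fold, and the only one near $\iota z$, if any, is its reversal. So some $F_a$ vanishes.

It remains to check property 3. A variation $f$ supported near $z$ moves the caustic by $\dot\phi$, a nonvanishing multiple of $\partial_{\xi_1}f|_\Sigma$. Along $\Sigma$, the field $\partial_{\xi_1}$ is a multiple of $X$ plus a nonzero field tangent to $\Sigma$. Hence local first integrals $f$ produce arbitrary germs $\dot\phi$. The variation of $F_a$ is $-X\dot\phi(z_a)+\text{const}\cdot\dot\phi(y_0)$ in the first case, and $-\dot\phi(y_0)$ in the second. Neither functional is zero.

*Choice of points.* In all three cases, the allowed points $z$ meet a set of orbits of positive measure in a flow box. By Sard's theorem and (6), almost every point of $\Lambda$ lies over a regular value of $\pi|_\Lambda$.

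We can therefore choose distinct, nearby, allowed points $z_1,\dots,z_{n+1}$ whose orbits lie over regular values at almost all small times. In case (c) their projections are distinct. In cases (a) and (b), each $R$ is supported at the single point $z_i$.

*Step 3: independence.* Choose any one constraint $F_i$ at each $z_i$. We show that the functionals
$$\mathcal L_i(q)=R_i(f_q)+R_i'(q)$$
are linearly independent on $\mathcal Q$.

Suppose $\sum\kappa_i\mathcal L_i=0$ with $\kappa_1\ne0$. Put $R=\sum\kappa_iR_i$, and define a distribution on $\Lambda$ by $T_0(a)=R(f_a)$. Then $T_0(Xf)=-R(f)$. Taking $q=V(x)p$ shows that $\pi_*T_0=0$ away from the points $\pi z_i$. Let $T=T_0+\iota_*T_0$, a distribution on $\Gamma$.

Take flow-box coordinates $(t,y)$ on $\Lambda$ centred at $z_1$. For $\pm t>0$, invariance gives $T=T_\pm(y)$. By properties 2 and 3, $T_+-T_-$ is nonzero and supported at $y=0$. Its Fourier transform is a nonzero polynomial, so its wave front set at $0$ contains every direction.

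Now take small $t\ne0$ such that $(t,0)$ lies over a regular value $x$ different from all $\pi z_i$. Near $x$, the set $\Gamma$ consists of finitely many sheets $\pm\xi_l$, with the $\xi_l$ pairwise nonparallel. Let $\xi_1$ be the sheet through $(t,0)$.

The projections $T_l$ of $T$ from the sheets $\xi_l$ satisfy $\sum T_l=0$. Each solves a transport equation, so $\operatorname{WF}_x(T_l)\subset\xi_l^\perp$. Hence
$$\operatorname{WF}_x(T_1)\subset\bigcup_{l\ne1}\xi_1^\perp\cap\xi_l^\perp .$$
We can do this for both signs of $t$. So the wave front sets of $T_+$ and $T_-$ at $0$ lie in finitely many proper subspaces of $\mathbb R^{n-1}$. This is a contradiction.

*Step 4: proof of the claim.* There are finitely many choices of $(F_1,\dots,F_{n+1})$. For each, $\det(\mathcal L_i(e_l))\ne0$ on an open dense set of tuples $(e_l)\in\mathcal Q^{n+1}$. So we can choose a rational space $E$ on which every tuple $(\mathcal L_i)$ is injective.

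For small $q\in E$ with $p+q\in\mathcal B$, some choice of constraints vanishes at $(p+q,\Lambda_{p+q})$. By (11), $\mathcal L_i(q)=O(|c|)+o(|q|)$ for all $i$. This gives (10). ∎

A torus without critical points covers $M$, so by our convention it is a graph. Propositions 7 and 8 therefore show that **for almost every metric, every KAM torus is calibrated**.

## 6. Proofs of the theorems

For Theorems 1 and 2, fix a metric for which Proposition 5 holds and all KAM tori are calibrated.

### Proof of Theorem 1

Let $\mathcal E'$ be the window for $[\lambda_m-2h^N,\lambda_m+2h^N]$. By (2), the unit vectors of $\mathcal U_m$ are within $O(h^\infty)$ of $\mathcal E_m\subset\mathcal E'$.

Let $a$ be even, and take $q,f$ as in (5). The function $b=q+Xf-a$ vanishes to second order on $\Gamma$, so $W_{u_m}(b)=O(h)$ by (2). For unit $v\in\mathcal E'$, equation (1) and Proposition 5 give
$$W_v(a)\le W_v(q)+O(h)=W_{u_m}(q)+O(h)=W_{u_m}(a)+O(h).$$
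Applying this also to $-a$, we obtain
$$W_v(a)=W_{u_m}(a)+O(h)\quad\text{for all even }a.\tag{12}$$
The lifts of real functions are asymptotically even, so this proves $W_\psi\to\mu_\Gamma$.

It remains to show that no unit vector $v\in\mathcal E_m$ is orthogonal to $\mathcal U_m$. Suppose there is one. By (12), $W_v(\varrho)=O(h)$ for $\varrho\asymp\operatorname{dist}(\cdot,\Gamma)^2$. Also $\|(h^2\Delta-1)v\|^2=O(h)$. The sharp Gårding inequality then gives
$$\langle\operatorname{Op}_h(c)v,v\rangle=O(h)\tag{13}$$
for every symbol $c$ that is constant at infinity and vanishes to second order on $\Gamma$.

Let $\phi$ be a cutoff equal to $1$ near $I=0$. Apply (13) to $1-\phi(I)-\phi(I\circ\iota)$, or to $1-\phi(I)$ in the symmetric case, and to $|I|^2\phi(I)$. In the nonsymmetric case we may replace $v$ by $\bar v$. Then (3) gives
$$\sum_{m'}\phi(I_{m'})|\langle v,u_{m'}\rangle|^2\ge\tfrac13,\qquad\sum_{m'}|I_{m'}|^2\phi(I_{m'})|\langle v,u_{m'}\rangle|^2=O(h).$$

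By Chebyshev's inequality and counting lattice points, there is $m'$ with $I_{m'}=O(\sqrt h)$ and $|\langle v,u_{m'}\rangle|\ge ch^{n/4}$. Necessarily $m'\ne m$. By (2), $|\lambda_m-\lambda_{m'}|\le h^N+O(h^\infty)$. So $u_{m'}$ is within $O(h^\infty)$ of $\mathcal E'$, and (12) applies to it. Thus, for every even $a$,
$$\langle\tilde a\rangle(I_m)-\langle\tilde a\rangle(I_{m'})=O(h),\qquad\omega\cdot(I_m-I_{m'})=O(h).\tag{14}$$

For each coordinate $I_i$, there is an even $a_i$ equal to $I_i+O(|I|^2)$ on $S^*M$ near $\Lambda$. This is clear in the nonsymmetric case. In the symmetric case, $\iota$ reverses a minimal linear flow, so it acts on $\Lambda$ by $\theta\mapsto\theta_0-\theta$. Since it is antisymplectic, $I\circ\iota=I+O(|I|^2)$, and we can symmetrize.

Then $\langle\tilde a_i\rangle=I_i+\gamma_i\,\omega\cdot I+O(|I|^2)$ for a constant $\gamma_i$. So (14) gives $I_m-I_{m'}=O(h)$, that is, $|m-m'|\le C$. But now
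$$|\lambda_m-\lambda_{m'}|=h\,|\omega\cdot(m-m')|+O(h^{3/2})\ge ch,$$
which is a contradiction. ∎

### Proof of Theorem 2

The set $\mathcal K$ is analytic, hence measurable. By Lusin's theorem applied to orbit closures, there are compact even unions of KAM tori $\mathcal K_i\subset\mathcal K$ with $\mu_L(\mathcal K_i)\to\mu_L(\mathcal K)$.

Fix $i$ and metrize weak convergence of measures. Let $G_\epsilon$ be the set of $j$ for which some torus $\Lambda\subset\mathcal K_i$ satisfies both of the following: $W_{\psi_j}$ is within $\epsilon$ of $\mu_\Gamma$, and $\psi_j$ is within $j^{-1/\epsilon}$ of one of the spaces $\mathcal U_m$ of $\Lambda$. We show that $G_\epsilon$ has lower density at least $\mu_L(\mathcal K_i)$.

Let $\varphi^h_w$, $w\in T^*M$, be Gaussian coherent states in normal coordinates. They satisfy
$$\langle\operatorname{Op}_h(c)\varphi_w^h,\varphi_w^h\rangle=c(w)+O(h),\qquad\int|\langle v,\varphi^h_w\rangle|^2\frac{dw}{(2\pi h)^n}\le(1+o(1))\|v\|^2.$$

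Let $z\in\mathcal K_i$ and $0<r<1$. Use the quasimodes of the torus through $z$, with semiclassical parameter $h'=h/r$. By (3) and Chebyshev's inequality,
$$\sum_{|I_m|\le R\sqrt{h'}}|\langle\varphi^h_{rz},u_m\rangle|^2\ge1-CR^{-2}-O(h).$$
By Theorem 1, each of these $u_m$ is within $O(h^\infty)$ of the span of the $\psi_j$ with $j\in G_\epsilon$ and $E_j\le h^{-2}$. Letting $h\to0$ and then $R\to\infty$ gives
$$\sum_{j\in G_\epsilon,\ E_j\le h^{-2}}|\langle\varphi^h_{rz},\psi_j\rangle|^2\to1.$$
Integrate over the cone $\{rz\}$. Fatou's lemma and Weyl's law give the density bound. No uniformity in the torus is needed.

A diagonal argument now gives a set $\mathcal R_i$, of lower density at least $\mu_L(\mathcal K_i)$, such that $\mathcal R_i\setminus G_\epsilon$ is finite for every $\epsilon$.

Consider any weak limit of $J^{-1}\sum_{j\le J,\,j\in\mathcal R_i}W_{\psi_j}$. It is supported in $\mathcal K_i$ and has mass at least $\mu_L(\mathcal K_i)$. By the local Weyl law it is at most $\mu_L$. Hence it equals $\mu_L|_{\mathcal K_i}$.

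Put $\mathcal R=\bigcup_i\big(\mathcal R_i\cap(J_i,J_{i+1}]\big)$, with $J_i$ increasing fast enough. This gives part 1 and the first limit in part 2. The local Weyl law gives the second.

For part 3, let $a_T$ be the time average of $a$ over $[0,T]$, and let $\bar a$ be its mean on $\mathcal K^c$. Egorov's theorem and Cauchy–Schwarz give
$$|W_{\psi_j}(a)-\bar a|^2\le W_{\psi_j}(|a_T-\bar a|^2)+o(1).$$
Average over $j\notin\mathcal R$ using part 2, and let $T\to\infty$. The right side tends to zero by the mean ergodic theorem. A diagonal extraction over a countable dense set of symbols finishes the proof. ∎

### Proof of Theorem 3

Put $p=\frac12|\xi|^2+tV$, and quantize $\xi$ as $h(D+k)$. The normal form of §2 applies at energy $E$, with angles chosen so that $x-\theta$ is periodic.

Apply Lemma 4 to each of the parameters $t,k_1,\dots,k_n$ in a bounded box, with
$$j\le h^{-n-1},\qquad\Theta=Ch^{-n-1},\qquad s=h^{2n+6},\qquad\delta=h^{2n+8}.$$
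Then $\sum_h\sum_j\int|D|/(sh^2)\le C\sum_hh^2<\infty$. So, for almost every $(t,k)$, the right side of (4) is $O(h^2)$. Here $\partial_tH=V$, $\partial_kH=h\xi$, and $N>2n+8$. Therefore the expectations of $V$ and $\xi$ vary by $O(h)$ over unit vectors in any spectral interval of length $4h^N$ at bounded energy.

The Hamilton–Jacobi equation supplies the calibration explicitly:
$$\tfrac12|\xi-P-\nabla v|^2=p+E-2tV-P\cdot\xi-H_pv .$$
So, on the window around $\lambda_m$, the expectation of the left side equals its value in $u_m$ up to $O(h)$. It is therefore $O(h)$. This gives (13) with the graph $\Lambda$ in place of $\Gamma$.

As before, a unit vector of $\mathcal E_m$ orthogonal to $u_m$ would yield $m'\ne m$ with
$$I_{m'}=O(\sqrt h),\qquad\lambda_m-\lambda_{m'}=O(h^N),\qquad\langle\xi\rangle(I_m)-\langle\xi\rangle(I_{m'})=O(h).$$
Since $\xi=H_px$, we have $\langle\xi\rangle=\nabla K_0+O(|I|^\infty)$. The Hessian of $K_0$ at $0$ is positive definite, because it is the $\theta$-average of the fibre Hessian of $p$ in a Weinstein chart that is affine on fibres. Hence $|m-m'|\le C$, and nonresonance of $\omega$ gives the same contradiction as in Theorem 1. ∎
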